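\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{prpstn}[thrm]{Proposition}
\newtheorem{crllry}[thrm]{Corollary}
\newtheorem{nthrm}{Theorem}
\renewcommand{\thenthrm}{\Alph{nthrm}}
\numberwithin{equation}{section}
\newcommand{\Mod}[1]{\ (\mathrm{mod}\ #1)}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\begin{document}

\title{Primes in a fixed residue class to moduli of size $x^{9/17}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an estimate of Bombieri--Vinogradov type for primes in a fixed residue class, with absolute values and an arbitrary power of $\log x$ saved, over all moduli $q_1q_2$ with $q_i\le Q_i$, provided that $Q_1Q_2^2<x^{1-\epsilon}$ and $Q_1^{12}Q_2^7<x^{4-\epsilon}$. This removes one of the three hypotheses of a theorem of Maynard and raises the exponent from $11/21$ to $9/17$. When $Q_1$ is a small power of $x$, we also weaken the first hypothesis to $Q_2\le x^{1/2-\epsilon}$.

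The main new ingredient is an estimate, valid for all moduli up to $x^{9/17}$, for convolutions with a factor of any size between $x^\epsilon$ and $x^{1/7}$. It comes from amplification and hyperbolic lattice point counting. A second ingredient is a bound for Kloosterman fractions with three arbitrary coefficients.
\end{abstract}
\maketitle

\section{Introduction}

Fix an integer $a\neq0$, and for $(q,a)=1$ put
\[
E(x;q)=\pi(x;q,a)-\frac{\pi(x)}{\phi(q)}.
\]
The Siegel--Walfisz theorem shows that this error is small when $q$ is at most a power of $\log x$. The Generalized Riemann Hypothesis would allow $q$ almost as large as $x^{1/2}$. Bombieri \cite{Bom} and Vinogradov \cite{Vin} reached that range on average: for each $A>0$ there is a $B_1$ such that
\begin{equation}\label{eq:BV}
\sum_{\substack{q\le x^{1/2}(\log x)^{-B_1}\\(q,a)=1}}|E(x;q)|\ll_A\frac{x}{(\log x)^A}.
\end{equation}
The Elliott--Halberstam conjecture predicts the same bound for $q\le x^{1-\epsilon}$.

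Results for moduli beyond $x^{1/2}$ go back to Bombieri, Fouvry, Friedlander and Iwaniec (see \cite{Fou,BFI1,BFI2}). Those which keep both the absolute values and the error term of \eqref{eq:BV} ask that the moduli factorize. Maynard \cite{May} showed that a single factor of suitable size is enough. We enlarge the set of sizes which are allowed.

\begin{thrm}\label{thrm:Main}
Let $\epsilon>0$, and let $Q_1,Q_2\ge1$ satisfy
\begin{align}
Q_1Q_2^2&<x^{1-\epsilon},\label{eq:C1}\\
Q_1^{12}Q_2^7&<x^{4-\epsilon}.\label{eq:C2}
\end{align}
Then, for any $A>0$,
\begin{equation}\label{eq:Goal}
\sum_{\substack{q_1\le Q_1\\(q_1,a)=1}}\sum_{\substack{q_2\le Q_2\\(q_2,a)=1}}|E(x;q_1q_2)|\ll_{a,\epsilon,A}\frac{x}{(\log x)^A}.
\end{equation}
\end{thrm}

The product $Q_1Q_2$ is largest in the following case.

\begin{crllry}\label{cor:917}
The bound \eqref{eq:Goal} holds for $Q_1=x^{1/17}$ and $Q_2=x^{8/17-\epsilon}$.
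\end{crllry}

For small $Q_1$ we can also go past \eqref{eq:C1}.

\begin{thrm}\label{thrm:Half}
Let $\delta_0=10^{-5}$. For every $\epsilon>0$, the bound \eqref{eq:Goal} holds for $Q_1=x^{\delta_0}$ and $Q_2=x^{1/2-\epsilon}$.
\end{thrm}

We have not optimized $\delta_0$; the point is that it does not depend on $\epsilon$. The sum includes the terms with $q_1=1$, so the exponent $1/2$ cannot be increased without extending \eqref{eq:BV} itself. In terms of divisors, the two theorems give the following.

\begin{crllry}\label{cor:Divisor}
Let $0<\delta<1/34$ and $\epsilon>0$. Let $\mathcal Q$ be the set of $q\le x^{1/2+\delta}$ which are coprime to $a$ and have a divisor $d$ with
\[
x^{2\delta+\epsilon}<d<x^{1/10-7\delta/5-\epsilon}.
\]
Then $\sum_{q\in\mathcal Q}|E(x;q)|\ll_{a,\delta,\epsilon,A}x(\log x)^{-A}$ for any $A>0$. If $\delta<\delta_0/2$, the lower limit for $d$ may be replaced by $x^{\delta+\epsilon}$.
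\end{crllry}

One would most like to have this for all $q\le x^{1/2+\delta}$, and we do not achieve that. Some convolutions, such as those of four factors of size $x^{1/4}$, remain out of reach for prime moduli.

\subsection{Comparison with previous results}
The closest earlier results are \cite[Theorem 1.1]{May} and \cite[Theorem 1.1]{Li}.

\begin{nthrm}[Maynard]\label{thrm:A}
The bound \eqref{eq:Goal} holds if $Q_1,Q_2$ satisfy \eqref{eq:C1}, \eqref{eq:C2} and also $Q_1^{20}Q_2^{19}<x^{10-\epsilon}$.
\end{nthrm}

\begin{nthrm}[R. Li]\label{thrm:B}
Assume \eqref{eq:C1} and \eqref{eq:C2}. Then \eqref{eq:Goal} holds with $|E(x;q_1q_2)|$ replaced by $\lambda_{q_1}\lambda'_{q_2}E(x;q_1q_2)$, for any divisor-bounded $\lambda,\lambda'$.
\end{nthrm}

Theorem \ref{thrm:Main} contains both. It raises the exponent $11/21=0.5238\ldots$ of Theorem \ref{thrm:A} to $9/17=0.5294\ldots$, and it replaces the bilinear weights of Theorem \ref{thrm:B} by absolute values.

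For smooth moduli, Stadlmann \cite{Sta} obtained the exponent $21/40$, following Zhang \cite{Zha} and Polymath \cite{Pol}. These results are uniform in $a$, which ours are not. Larger exponents are known if the absolute values are replaced by weights with more structure, as in \cite{BFI1,Lic}.

Our main input, Proposition \ref{prp:Short}, concerns convolutions with a short factor of length $N$, averaged over all moduli $q\sim Q$. These were studied by Fouvry \cite{Fou}, Fouvry and Radziwi\l\l\ \cite{FR}, Wright \cite{Wri}, Dong, Robles and Zeindler \cite{DRZ}, and Pascadi \cite{Pas}. At $Q=x^{9/17}$, up to factors $x^\epsilon$, \cite{Pas} covers $N<x^{1/442}$ and \cite{Fou} covers $x^{1/17}<N<x^{13/102}$. We cover the whole range $x^\epsilon\le N\le x^{0.145}$.

\section{Outline}

\subsection{The critical cases}
Conditions \eqref{eq:C1} and \eqref{eq:C2} come from an estimate of Zhang type for two factors near $x^{1/2}$. The limit $11/21$ in \cite{May} arises elsewhere, from a short factor multiplied by three smooth factors. It arises twice, with the short factor of size $x^{1/21}$ and of size $x^{1/7}$. We treat every short factor without factorizing the modulus. We can then sieve out all primes below $x^{1/7}$, and what remains is accessible to known estimates.

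\subsection{Short factors}
Put $P=Q^2/x$. The dispersion method leads to a bilinear form in $r_1,r_2\sim Q$ with arbitrary coefficients and kernel
\[
\Phi(r_1,r_2)\approx\sum_{s,t\sim N}c_{s,t}\sum_{0<|h|\le PN}e\Bigl(\frac{ah(t-s)\overline{sr_1}}{tr_2}\Bigr).
\]
Following Fouvry \cite{Fou}, one can apply Cauchy's inequality in $r_1$ and $r_2$. The diagonal terms then require $N>P$. For smaller $N$ we use the amplifier of Duke, Friedlander and Iwaniec \cite{DFI}, of length about $P/N$. We keep $s$, $t$ and $h$ inside both applications of Cauchy's inequality.

This amplifier was refined by Bettin and Chandee \cite{BC}, and was combined with spectral theory in \cite{DRZ,Pas}. Our order of steps is closest to that of Pascadi, who also remarks that one could try to retain the numerator variables in the spectral step.

We do not pass through sums of Kloosterman sums. The quantities to be bounded are positive, so they are majorized by counts of points in hyperbolic discs. To these we apply the kernel method of Grimmelt and Merikoski \cite{GM}. The resulting error terms are controlled by two elementary counts of integer matrices. These counts also absorb part of the loss from exceptional eigenvalues, an idea which goes back to \cite{Pas2}.

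\subsection{Factors near $x^{1/2}$}
When \eqref{eq:C1} fails, the second application of Cauchy's inequality in Zhang's argument has too large a diagonal. We stop before that step. We are left with Kloosterman fractions $e(A\overline s/t)$ weighted by arbitrary functions of $s$, $t$ and $s-t$. Without the third weight, such sums can be handled by the bounds of \cite{DFI,BC}, as in \cite{FR2}. To remove all three weights, we write $(s,t)$ as a vector times a small matrix and apply the box norm inequality of Gowers \cite{Gow} to the matrix.

\section{Corollaries \ref{cor:917} and \ref{cor:Divisor} from the theorems}

The values in Corollary \ref{cor:917} satisfy \eqref{eq:C1} and \eqref{eq:C2}. For Corollary \ref{cor:Divisor} we may assume that $\epsilon$ is small. Restrict to $D<d\le2D$, and take $Q_1=2D$ and $Q_2=x^{1/2+\delta}/D$. Then
\[
Q_1Q_2^2\ll x^{1+2\delta}/D,\qquad Q_1^{12}Q_2^7\ll D^5x^{7/2+7\delta},
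\]
so Theorem \ref{thrm:Main} applies. If $\delta<\delta_0/2$ and $x^{\delta+\epsilon}\le D\le x^{2\delta+\epsilon}$, Theorem \ref{thrm:Half} applies instead. Summing over dyadic $D$ finishes the proof.

\section{Paper structure}

Section \ref{sec:Sieve} reduces both theorems to Propositions \ref{prp:Short} and \ref{prp:Half}. Section \ref{sec:Disp} converts these into exponential sums. Sections \ref{sec:Fouvry} and \ref{sec:Small} deduce Proposition \ref{prp:Short} from a mean value estimate, Proposition \ref{prp:Mean}, which is proved in Sections \ref{sec:Prep} and \ref{sec:Mean}. Section \ref{sec:Half} proves Proposition \ref{prp:Half}.

\section{Notation}

We write $\LL=\log x$, $z_0=x^{1/(\log\log x)^3}$, $e(t)=e^{2\pi it}$ and $\vartheta=7/64$. The relation $n\sim N$ means $N<n\le2N$. The relation $X\lessapprox Y$ means $|X|\le x^{o(1)}Y$. The least and greatest prime factors of $n$ are $P^-(n)$ and $P^+(n)$. In a fraction, $\overline n$ is the inverse of $n$ modulo the denominator. We often use the divisor bound and the inequality $\sum_{n\le N}(n,m)\le N\tau(m)$.

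The constant $\eta>0$ is fixed and sufficiently small. Implied constants may depend on $a,\epsilon,\eta$ and on the fixed constants $B_0,B_1$ below. As in \cite{May}, $\psi_0\ge0$ is a smooth function supported on $[1/2,5/2]$ and equal to $1$ on $[1,2]$, with $\|\psi_0^{(j)}\|_\infty\ll(4^jj!)^2$.

Throughout, $Q=x^\theta$ satisfies
\begin{equation}\label{eq:Q}
x^{1/2}\LL^{-B_1}\le Q\le x^{9/17},
\end{equation}
and $\mathcal Q$ is a set of integers $q\sim Q$ coprime to $a$. We say that $\mathcal Q$ has \emph{type} $(Q_1,Q_2)$ if $Q\asymp Q_1Q_2$ and each $q\in\mathcal Q$ is a product $q_1q_2$ with $q_i\sim Q_i$. For finitely supported $f$, put
\[
\Delta(f;q)=\sum_nf(n)\Bigl(\one_{n\equiv a\Mod q}-\frac{\one_{(n,q)=1}}{\phi(q)}\Bigr).
\]
We call $f$ \emph{equidistributed} if $\sum_{q\in\mathcal Q}|\Delta(f;q)|\ll_Ax\LL^{-A}$ for every $A$. This is always meant uniformly over the sequences being considered.

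A sequence $\alpha$ is \emph{at scale} $N$ if it is supported on $n\sim N$ and $|\alpha_n|\le\tau(n)^{B_0}$. It is \emph{admissible} if it is also supported on $P^-(n)\ge z_0$ and satisfies the Siegel--Walfisz condition
\[
\sum_{\substack{n\equiv b\Mod q\\(n,d)=1}}\alpha_n-\frac1{\phi(q)}\sum_{(n,dq)=1}\alpha_n\ll_A\frac{N\tau(d)^{B_0}}{(\log N)^A}
\]
for all $A$, $d$, $q$ and $(b,q)=1$.

\section{Sieve decomposition}\label{sec:Sieve}

Our two new convolution estimates are as follows. In these and in Lemma \ref{lmm:Zhang}, $\alpha$ is admissible at scale $N$, $\beta$ is at scale $M$, and $MN\asymp x$.

\begin{prpstn}[Short factor estimate]\label{prp:Short}
If $x^\eta\le N\le x^{0.145}$, then $\alpha*\beta$ is equidistributed, for any $\mathcal Q$.
\end{prpstn}

\begin{prpstn}[Estimate near $x^{1/2}$]\label{prp:Half}
Let $\mathcal Q$ have type $(Q_1,Q_2)$ with $Q_1\le x^{2\delta_0}$ and $Q_2\le x^{1/2-\eta}$. If $x^{1/2}\ll N\le x^{1/2+4\delta_0}$, then $\alpha*\beta$ is equidistributed.
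\end{prpstn}

We combine them with three known estimates.

\begin{lmm}[{\cite[Proposition 8.2]{May}}]\label{lmm:Zhang}
Let $\mathcal Q$ have type $(Q_1,Q_2)$ with $Q_1^{12}Q_2^7\le x^{4-\eta}$. If $x^\eta Q_2\le N\le x^{1-\eta}/Q_2$, then $\alpha*\beta$ is equidistributed.
\end{lmm}

\begin{lmm}[Triple convolutions]\label{lmm:Triple}
Consider three admissible sequences at scales $x^\kappa,x^\lambda,M\ge x^\eta$, where $x^{\kappa+\lambda}M\asymp x$ and $\kappa+\lambda\ge\theta+\eta$. Their convolution is equidistributed in each of the following cases:
\begin{enumerate}
\item[(a)] $\kappa\le1-\theta-\eta$, \ $\kappa+\lambda\le\frac{153}{224}-\frac\theta7-\eta$, \ $\kappa+4\lambda\le\frac{57}{32}-\theta-\eta$;
\item[(b)] $3\kappa+2\lambda\le\frac32-\eta$, \ $3\kappa+4\lambda\le2-\eta$, \ $2\kappa+5\lambda\le2-\eta$.
\end{enumerate}
\end{lmm}

Part (a) is \cite[Proposition 8.3]{May}. Part (b) is \cite[Theorem 3]{BFI2}, in the form given in \cite[Lemma 8.4]{May}. Since $\theta\le9/17$, the last two conditions in (a) hold whenever $\kappa+\lambda\le0.607$ and $\kappa+4\lambda\le1.251$.

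\begin{lmm}[Three smooth factors]\label{lmm:d3}
Let $x^\eta\le N_1\le N_2\le N_3$ and $MN_1N_2N_3\asymp x$. Let $\beta$ be at scale $M$, and let $f_i$ be the indicator of the integers with $P^-(n)\ge z_0$ in a subinterval of $[N_i,2N_i]$. If $\mathcal Q$ has type $(Q_1,Q_2)$ and
\[
\frac{MQ_1^3Q_2^{5/2}}{x^{1-\eta}}\le N_3\le\frac{x^{2-\eta}}{MQ_1^2Q_2^3},
\]
then $\beta*f_1*f_2*f_3$ is equidistributed.
\end{lmm}

This is \cite[Lemma 20.7]{May} with $Q_1$ and $Q_2$ interchanged. The passage from bounded to divisor-bounded $\beta$ is made immediately after it there. The statement in \cite{May} also lists the hypothesis $M\ge x^\epsilon$, but its proof does not use this.

\begin{prpstn}[Reduction to nearly balanced convolutions]\label{prp:Reduce}
Let $\xi\le1-\theta-2\eta$, and suppose that
\begin{enumerate}
\item[(i)] $\alpha*\beta$ is equidistributed whenever $\alpha,\beta$ are admissible at scales $N,M\ge x^{\xi-\eta}$ with $MN\asymp x$;
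\item[(ii)] each $q\in\mathcal Q$ has a divisor $x^\tau$ with $\xi+3\theta-2+6\eta\le\tau\le1/9$.
\end{enumerate}
Then the indicator of the primes $p\sim x$ is equidistributed.
\end{prpstn}

\begin{proof}[Proof of Theorems \ref{thrm:Main} and \ref{thrm:Half} assuming Propositions \ref{prp:Half} and \ref{prp:Reduce}]
We may take $\epsilon$ small, and we put $\eta=\epsilon/100$. By Cauchy's inequality and the trivial bound $E(x;q)\ll x/\phi(q)$, it suffices to count each modulus once. By \eqref{eq:BV} and dyadic subdivision, we may then consider a set $\mathcal Q$ of type $(Q_1,Q_2)$ with $Q\ge x^{1/2}\LL^{-B_1}$.

Primes below $x\LL^{-C}$ are negligible for large $C$, and we split the others dyadically. Renaming $x$ changes it only by a power of $\LL$. So it suffices to check the hypotheses of Proposition \ref{prp:Reduce}.

In Theorem \ref{thrm:Main} we have $(Q_1Q_2)^{17}=(Q_1Q_2^2)^5Q_1^{12}Q_2^7$, which gives \eqref{eq:Q}. Moreover
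\[
Q_2\le x^{1-\theta-\epsilon/2},\qquad x^{2\theta-1+\epsilon/2}\le Q_1\le x^{1/10}.
\]
Take $\xi=1-\theta-2\eta$. Lemma \ref{lmm:Zhang} gives (i), and the divisor $q_1$ gives (ii).

In Theorem \ref{thrm:Half} we have $\theta\le1/2+\delta_0$. Take $\xi=1/2-7\delta_0/2$. Proposition \ref{prp:Half}, with $N$ the larger scale, gives (i). The divisor $1$ gives (ii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:Reduce} assuming Proposition \ref{prp:Short}]
If a divisor-bounded $f$ is supported on $O(x\LL^{1-C})$ integers $n\asymp x$, then Cauchy's inequality gives
\begin{equation}\label{eq:SmallSet}
\sum_{q\in\mathcal Q}|\Delta(f;q)|\ll\sum_n|f(n)|(\tau(n-a)+\LL)\ll x\LL^{O(1)-C/2}.
\end{equation}
To \emph{separate variables} is to cut each of them into intervals $(Y,(1+\LL^{-C})Y]$, with $C$ large. Consider a condition comparing a product of variables with a number $T\ge z_0$. It is constant on each resulting box, unless the product is $T(1+O(\LL^{-C}))$ there. Those boxes are negligible by \eqref{eq:SmallSet}.

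Let $z=x^{0.1445}$, and let $\rho$ be the indicator of the integers $n>1$ with $P^-(n)>z$. Since $z^7>2x$, Linnik's identity gives
\[
\rho(n)\frac{\Lambda(n)}{\log n}=\sum_{j=1}^6\frac{(-1)^{j-1}}j\rho^{*j}(n)\qquad(n\sim x).
\]
Proper prime powers are negligible. After separating variables, we must treat $\rho_1*\dots*\rho_j$, where $\rho_i$ is the restriction of $\rho$ to a short interval $I_i$. The scale of $\rho_i$ is $\asymp x^{\nu_i}$, with
\[
\nu_1\ge\dots\ge\nu_j\ge0.144,\qquad\nu_1+\dots+\nu_j=1.
\]
Any convolution of some of the $\rho_i$ is admissible, by the Siegel--Walfisz theorem applied to the largest prime factor. So by (i) we may assume that no subsum of the $\nu_i$ lies in $[\xi,1-\xi]$. Note that $\xi<1/2$.

We claim that any of the $\rho_i$ may be replaced, one after another, by
\[
\rho_i^\sharp(n)=\one_{n\in I_i}\one_{P^-(n)\ge z_0}\sum_{d\mid n,\ d\le x^\eta}\mu(d).
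\]
The difference $\rho_i-\rho_i^\sharp$ is the same expression taken over $d>x^\eta$ with $P^+(d)\le z$. Such a squarefree $d$ is uniquely $d_1pd_2$ with $p$ prime, $P^+(d_1)<p<P^-(d_2)$ and $d_1\le x^\eta<d_1p$. Separate the variables $d_1,p,d_2,n/d$. In the condition $p<P^-(d_2)$, replace $p$ by the right endpoint of its interval. This only affects integers with two prime factors at least $z_0$ and of ratio at most $1+\LL^{-C}$, so \eqref{eq:SmallSet} applies.

The variable $d_1p\in(x^\eta,x^{0.145}]$ is now independent of the others. Its coefficients are admissible, because $p\ge z_0$ runs over an interval for each $d_1$. Proposition \ref{prp:Short} therefore proves the claim.

\smallskip
\textbf{Case 1: $\nu_1>1-\xi$.} Replace $\rho_1$ by $\rho_1^\sharp$. The variable $n/d$ has size $Y\gg Qx^\eta$ and runs over the integers of an interval with no prime factor below $z_0$. By the fundamental lemma \cite[Lemma 6.3]{IK}, the number of these in a reduced class modulo $q$ is independent of the class, up to $O_A(Y\LL^{-A}/\phi(q))$. This suffices. From now on $\nu_1<\xi$, and so $j\ge3$.

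\smallskip
\textbf{Case 2: $j=3$.} Replace every $\rho_i$ by $\rho_i^\sharp$ and separate variables. We get convolutions as in Lemma \ref{lmm:d3}, with $M\ll x^{3\eta}$ and $N_3=x^\nu$, where $1/3-2\eta\le\nu\le\xi+\eta$. For moduli with a divisor of size $x^\tau$, that lemma covers
\[
\tfrac52\theta+\tfrac12\tau-1+5\eta\le\nu\le2-3\theta+\tau-5\eta.
\]
With $\tau=0$ this includes $[0.33,0.4]$. With the divisor from (ii), placed in dyadic ranges, it includes $[0.4,\xi+\eta]$.

\smallskip
\textbf{Case 3: $j\ge4$.} We argue much as in \cite[\S9]{May}. Lemma \ref{lmm:Triple} applies in each of the following situations.
\begin{itemize}
\item Three exponents have sum in $(1-\xi,0.6]$. Let $\lambda$ be the least of them and $\kappa$ the sum of the other two. Then $\kappa\le0.456$ and $\kappa+4\lambda\le1.2$, so (a) holds.
\item Two exponents $\kappa\ge\lambda$ have sum in $(1-\xi,0.571]$. If $\lambda\le0.225$, then $\kappa\le0.427$ and $\kappa+4\lambda\le1.246$, so (a) holds. Otherwise $3\kappa+2\lambda\le1.488$ and $2\kappa+5\lambda\le3\kappa+4\lambda\le1.9985$, so (b) holds.
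\end{itemize}
If $j=6$, use $\nu_1+\nu_2+\nu_3\in[0.5,0.568]$. If $j=5$, one of $\nu_1+\nu_2\le0.568$ and $\nu_3+\nu_4+\nu_5\le0.6$ exceeds $1-\xi$.

If $j=4$, then $\nu_2+\nu_3\le\frac23(1-\nu_4)<0.571$, so we may assume $\nu_2+\nu_3<\xi$. Let $\kappa\le\mu$ be the numbers $\nu_1$ and $\nu_2+\nu_3$ in increasing order, and let $\lambda=\nu_4\le\mu/2$. Then $1\le5\mu/2$, so $0.4\le\mu<\xi$. Hence $\kappa<\xi$, $\kappa+\lambda\in(1-\xi,0.6]$ and $\kappa+4\lambda\le1+\mu/2\le1.25$. Thus (a) holds.
\end{proof}

It remains to prove Propositions \ref{prp:Short} and \ref{prp:Half}.

\section{Dispersion estimates}\label{sec:Disp}

By \cite[Lemma 13.10]{May}, we may discard the moduli whose $z_0$-smooth part exceeds $x^{1/\log\log x}$. For the others we use \cite[Proposition 14.4]{May}, with the auxiliary variables $d,e$ there equal to $1$.

\begin{lmm}[Reduction to exponential sums]\label{lmm:Disp}
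Let $\lambda_{u,r}$ be bounded and supported on $u\sim U$, $r\sim R$ with $(ur,a)=1$ and $P^-(r)\ge z_0$. Let $\alpha$ be admissible at scale $N$ and let $\beta$ be at scale $M$, with $MN\asymp x$. Suppose that $N>U\LL^C$ and $M>\LL^C$, where $C$ is large in terms of $A$ and $B_0$. Then
\[
\sum_{u,r}\lambda_{u,r}\Delta(\alpha*\beta;ur)\ll_Ax\LL^{-A}+MU^{1/2}\LL^{O(1)}(|\mathscr E_1|+|\mathscr E_2|)^{1/2}.
\]
Here $H_i=\LL^5UR^i/M$, and
\begin{align*}
\mathscr E_1&=\sum_{u,r_1,r_2}\frac{\lambda_{u,r_1}\overline{\lambda_{u,r_2}}}{\phi(ur_2)ur_1}\sum_{\substack{(t,ur_1)=1\\(s,ur_2)=1}}\alpha_t\overline{\alpha_s}\sum_{0<|h|\le H_1}\widehat\psi_0\Bigl(\frac{hM}{ur_1}\Bigr)e\Bigl(\frac{ah\overline t}{ur_1}\Bigr),\\
\mathscr E_2&=\sum_{\substack{u,r_1,r_2\\(u,r_2)=1}}\frac{\lambda_{u,r_1}\overline{\lambda_{u,r_2}}}{ur_1r_2}\sum_{\substack{(s,t)\in\mathcal P_u\\(sr_1,tr_2)=1}}\alpha_t\overline{\alpha_s}\sum_{0<|h|\le H_2}\widehat\psi_0\Bigl(\frac{hM}{ur_1r_2}\Bigr)e\Bigl(\frac{ah\overline{tr_2}}{ur_1}+\frac{ah\overline{sur_1}}{r_2}\Bigr).
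\end{align*}
The set $\mathcal P_u$ consists of the coprime pairs $s,t\sim N$ with $(st,a)=1$, $s\equiv t\Mod u$ and $|s-t|\ge N\LL^{-C}$.
\end{lmm}

So we need to bound $\mathscr E_1$ and $\mathscr E_2$ by $N^2/U$ with a power saving. For $(s,t)\in\mathcal P_u$ put
\[
k=k(s,t)=a(t-s)/u,
\]
and note that $(k,st)=1$. By reciprocity, the exponential in $\mathscr E_2$ equals
\begin{equation}\label{eq:Phase}
e\Bigl(\frac{hk\overline{sr_1}}{tr_2}\Bigr)e\Bigl(\frac{ah}{utr_1r_2}\Bigr).
\end{equation}
The second factor is $1+O(\LL^5/x)$. Dropping it costs $\lessapprox N^2H_2/(Ux)$, which is acceptable because $H_2<x^{1/2}$ in both applications.

We now specialize to Proposition \ref{prp:Short}. Write $q=ur$, where $u$ is the part of $q$ composed of primes below $z_0$, and choose $\lambda_{u,r}$ to remove the absolute values. Put $P=\max(1,Q^2/x)$. After dyadic subdivision we have
\begin{equation}\label{eq:Sizes}
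U=x^{o(1)},\quad P\le x^{1/17},\quad R^2=Px^{1+o(1)},\quad|k|=Nx^{o(1)},\quad H_2\lessapprox PN.
\end{equation}
Also $H_1<1$, so $\mathscr E_1=0$.

Fix $u$. By the decay of $\widehat\psi_0$, we may replace the sharp cutoff on $h$ by smooth dyadic pieces $|h|\asymp H$, where $1/2\le H\lessapprox PN$. On each piece, Fourier inversion in $\log(r_1r_2/R^2)$ writes the weight as $\int w_y(h/H)(r_1r_2)^{iy}dy$, with $w_y^{(j)}\ll_j(1+|y|)^{-2}$. It therefore suffices to show, for some fixed $\eta'>0$, that
\begin{equation}\label{eq:Target}
\mathscr S:=\sum_{r_1,r_2\sim R}\gamma_{r_1}\gamma'_{r_2}\Phi(r_1,r_2)\ll R^2N^2x^{-\eta'},
\end{equation}
where
\[
\Phi(r_1,r_2)=\sum_{\substack{(s,t)\in\mathcal P_u\\(sr_1,tr_2)=1}}c_{s,t}\,\Theta\Bigl(\frac{k\overline{sr_1}}{tr_2}\Bigr),\qquad\Theta(\omega)=\sum_{h\in\Z}w\Bigl(\frac hH\Bigr)e(h\omega).
\]
Here $\gamma,\gamma',c$ are $1$-bounded, and $w$ is supported on $1/2\le|t|\le2$ with $w^{(j)}\ll_j1$. The formula defines $\Phi(r_1,r_2)$ for all $r_1\in\Z$ and $r_2\ge1$.

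\begin{prpstn}[Mean value estimates]\label{prp:Mean}
In this setting the following hold.

\textup{(a)} We have
\[
\sum_{r_1,r_2\asymp R}|\Phi(r_1,r_2)|^2\lessapprox R^2N^3P+RN^5P(N^2+PN)\Bigl(\frac x{N^5}\Bigr)^\vartheta.
\]

\textup{(b)} Let $1\le N,L\le x^{1/16}$ and $B=N^2L\ge PN$. Let $f\ge1$ be an integer, let $D\ge1/2$ with $fD\ll L$, and put $V=R/f$. For $1$-bounded $\zeta$ define
\[
\Psi(v_1,v_2)=\sum_{\substack{\ell_1,\ell_2\sim L\\\text{distinct primes}}}\ \sum_{\substack{d\sim D,\ r\in\Z\\dr=\ell_1v_1-\ell_2v_2}}\zeta_{\ell_1,\ell_2,d}\,\Phi(r,fv_1)\overline{\Phi(r,fv_2)}.
\]
Then
\[
\sum_{\substack{v_1,v_2\sim V\\(v_1,v_2)=1}}|\Psi(v_1,v_2)|^2\lessapprox V^2B^3PN+VB^6L^2P^2N^2\Bigl(\frac x{N^9}\Bigr)^\vartheta.
\]
\end{prpstn}

The next two sections deduce \eqref{eq:Target}, and hence Proposition \ref{prp:Short}. Put $\eta_0=1/2000$.

\section{Fouvry-style estimates up to $x^{1/7}$}\label{sec:Fouvry}

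By \eqref{eq:Sizes}, for every $N\le x^{0.145}$ we have
\begin{equation}\label{eq:Num}
\frac{N^3P}R\Bigl(\frac x{N^5}\Bigr)^\vartheta\lessapprox N^{157/64}P^{1/2}x^{-25/64}\le x^{-1/200}.
\end{equation}

\begin{proof}[Proof of \eqref{eq:Target} for $N\ge Px^{\eta_0}$, assuming Proposition \ref{prp:Mean}]
Cauchy's inequality, part (a) and \eqref{eq:Num} give $|\mathscr S|^2\lessapprox R^4N^4(P/N+x^{-1/200})$.
\end{proof}

\section{Small divisor estimates up to $x^{1/17}$}\label{sec:Small}

\begin{proof}[Proof of \eqref{eq:Target} for $N<Px^{\eta_0}$, assuming Proposition \ref{prp:Mean}]
Put $L=Px^{2\eta_0}/N$. Then $L\ge x^{\eta_0}$, $N,L\le x^{1/16}$ and $B=N^2L=PNx^{2\eta_0}$. Splitting $\mathscr S$ into three parts, we may assume that $\gamma'$ is supported on an interval of length $R/3$.

For each $r\sim R$ there are $\gg L/\LL$ primes $\ell\sim L$ not dividing $r$. Average $\sum_{r'}\gamma'_{r'}\Phi(r,r')$ over these primes, and group the terms by the class of $\ell r'$ modulo $r$. Cauchy's inequality in $r$ and this class gives $|\mathscr S|^2\lessapprox R^2L^{-2}\mathscr T$, where
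\[
\mathscr T=\sum_r\psi_0\Bigl(\frac rR\Bigr)\sum_{\ell_1,\ell_2\nmid r}\ \sum_{\ell_1r_1\equiv\ell_2r_2\Mod r}\gamma'_{r_1}\overline{\gamma'_{r_2}}\,\Phi(r,r_1)\overline{\Phi(r,r_2)}.
\]
We must bound $\mathscr T$ by $R^2B^2$ with a power saving.

Consider first the terms with $\ell_1r_1=\ell_2r_2$. Either side determines the other up to $x^{o(1)}$ choices, so they contribute $\lessapprox L\sum_{r,r_1\asymp R}|\Phi(r,r_1)|^2$. Since $N^2+PN\le2B$, part (a) and \eqref{eq:Num} show that this is $\lessapprox R^2B^2(x^{-2\eta_0}+x^{-1/200})$.

By symmetry it remains to treat $\ell_1r_1>\ell_2r_2$. Here $\ell_1\neq\ell_2$, since otherwise $r\mid r_1-r_2$ with $0<|r_1-r_2|\le R/3$. Non-zero terms have $(r,r_1r_2)=1$. For distinct primes, the congruence therefore already implies $\ell_1,\ell_2\nmid r$, and we drop this condition. Write $r_i=fv_i$ with $(v_1,v_2)=1$. As $(f,r)=1$, the congruence becomes
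\[
\ell_1v_1-\ell_2v_2=dr,\qquad1\le d\ll L/f.
\]
Fix $f$ and a dyadic range $d\sim D$. Put $\Omega=L/(fD)\gg1$ and
\[
t_1=\Omega\log\frac{\ell_1v_1}{\ell_2v_2},\qquad t_2=\log\frac{\ell_2v_2}{dR\Omega}=O(1).
\]
Then $\psi_0(r/R)=\psi_0(e^{t_2}\Omega(e^{t_1/\Omega}-1))$. After inserting a smooth cutoff in $t_2$, this is a function of $(t_1,t_2)$ with bounded support and bounded derivatives. So Fourier inversion separates $(v_1,v_2)$ from $(\ell_1,\ell_2,d)$ at bounded cost, and these terms are $\ll\sup_\zeta\sum_v|\Psi(v)|$.

Apply Cauchy's inequality and part (b). The sum over $f$ converges, since $V=R/f$. The total is
\[
\lessapprox R^2B^2\Bigl(\frac{PN}B+\frac{B^2L^2P^2N^2}R\Bigl(\frac x{N^9}\Bigr)^\vartheta\Bigr)^{1/2}.
\]
The first term in the bracket is $x^{-2\eta_0}$. The second is
\[
\frac{P^6N^{65/64}x^{7/64+8\eta_0}}R\lessapprox P^{417/64}x^{-25/64+10\eta_0}\le x^{-1/136+1/200}.
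\]
Both save a power of $x$.
\end{proof}

\section{Preparatory lemmas}\label{sec:Prep}

Let $G=\mathrm{SL}_2(\Z)$. Matrices of positive determinant act on the upper half-plane $\mathbb H$ and its boundary by M\"obius transformations. For an integer matrix $W$, we write $W\Z^2$ for the lattice spanned by its columns. Given $b,d\ge1$, put $T_j=\mat bj0d$, so that $T_j^{-1}\sigma=(d\sigma-j)/b$.

\begin{lmm}[Kloosterman fractions and lattices]\label{lmm:Hermite}
Let $W$ be an integer matrix of determinant $bd$, and let $g\in G$ have bottom row $v$. The entries of $vW$ have greatest common divisor $d$ if and only if $gW\Z^2=T_j\Z^2$ for some $j$, which is then unique modulo $b$. If in this case $vW=d(u_1,u_2)$ with $u_2>0$, then
\[
\overline{u_1}/u_2\equiv-T_j^{-1}gW(0)\Mod1.
\]
\end{lmm}

\begin{proof}
The first assertion is the Hermite normal form of $gW$. The matrix $T_j^{-1}gW$ lies in $G$ and has bottom row $(u_1,u_2)$, so its upper right entry is $-\overline{u_1}$ modulo $u_2$.
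\end{proof}

Let $\varrho$ denote hyperbolic distance. For $Y\ge1$, put $\kappa_Y(z,w)=e^{-\varrho(z,w)/2}$ if $e^{\varrho(z,w)/2}\le10Y$, and $\kappa_Y(z,w)=0$ otherwise. The next lemma is a version for radial kernels of \cite[Theorem 1.1]{GM}. This case has a short proof, which we include.

\begin{lmm}[Lattice points in discs]\label{lmm:Kernel}
Let $X\ge2$. There is a compactly supported function $K\ge0$ of $\varrho(z,w)$, of total mass $|K|\ll X^2$ and with $K\ge1$ for $e^\varrho\le X^2$, which has the following property. Let $\Gamma\le G$ be a congruence subgroup containing $-1$, let $\mu_1,\mu_2$ be compactly supported complex measures on $\mathbb H$, and let $Y_1,Y_2\ge1$. Then
\begin{multline*}
\iint\sum_{\gamma\in\Gamma}K(z,\gamma w)\,d\mu_1(z)d\mu_2(w)=\frac{6|K|\mu_1(\mathbb H)\mu_2(\mathbb H)}{\pi[G:\Gamma]}\\
+O\Bigl(X\log X\Bigl(1+\frac{X^2}{Y_1Y_2}\Bigr)^\vartheta(\mathcal K_1\mathcal K_2)^{1/2}\Bigr),
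\end{multline*}
with an absolute implied constant, where
\[
\mathcal K_i=\iint\sum_{\gamma\in\Gamma}\kappa_{Y_i}(z,\gamma w)\,d|\mu_i|(z)\,d|\mu_i|(w).
\]
\end{lmm}

\begin{proof}
Let $\chi_r$ be the indicator of $\varrho\le r$, and let $A_r$ be convolution with $\chi_r$ on $L^2(\Gamma\backslash\mathbb H)$. On the part of the spectrum with eigenvalue $1/4+t^2$, it acts by the Selberg transform \cite[Chapter 1]{Iwa}
\[
h_r(t)=2^{5/2}\int_0^r(\cosh r-\cosh\omega)^{1/2}\cos(t\omega)\,d\omega.
\]
Put $\nu=|\operatorname{Im}t|$. Away from the constant function we have $\nu\le\vartheta$, by Kim and Sarnak \cite[Appendix 2]{Kim}. For $r\ge1$ the formula gives $h_r(t)\ll re^{(1/2+\nu)r}$. If $t$ is imaginary it also gives $h_r(t)\gg e^{(1/2+\nu)r}$.

Take $r_0=2+2\log X$ and $K=\chi_1*\chi_{r_0}*\chi_1$. Let $f_i(z)=\int\sum_{\gamma\in\Gamma/\pm1}\chi_1(z,\gamma w)\,d\mu_i(w)$. The double integral equals $2\int_{\Gamma\backslash\mathbb H}f_1\cdot A_{r_0}f_2$, and the constant function gives the main term.

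Put $r_i=1+\log Y_i$ for $i=1,2$. On the rest of the spectrum $Y_i^{2\nu}\ll1+h_{r_i}(t)^2/Y_i$, and so
\[
h_{r_0}(t)\ll X\log X\Bigl(1+\frac{X^2}{Y_1Y_2}\Bigr)^\vartheta\prod_{i=1}^2\Bigl(1+\frac{h_{r_i}(t)^2}{Y_i}\Bigr)^{1/2}.
\]
By the spectral theorem and Cauchy's inequality, it is now enough to show that $\|f_i\|^2+Y_i^{-1}\|A_{r_i}f_i\|^2\ll\mathcal K_i$.

Two discs of radius $r$ with centres at distance $\varrho$ intersect inside the disc about the midpoint whose radius $r'$ satisfies $\cosh r'=\cosh r/\cosh(\varrho/2)$. Hence $\chi_r*\chi_r\ll e^{r-\varrho/2}\one_{\varrho\le2r}$. Since $\chi_r*\chi_1\ll\chi_{r+1}$, unfolding the two norms gives the required bound.
\end{proof}

\section{Mean value estimates}\label{sec:Mean}

We prove the two parts of Proposition \ref{prp:Mean} together. In part (a) put $J=1$, $\Psi=\Phi$, $L=f=D=1$, $B=N^2$ and $V=R$. In part (b) put $J=2$. In both cases $v=(v_1,v_2)$ runs over primitive row vectors with positive entries of size $V$.

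\subsection{Lifting to $G$}
The function $\Psi$ is a linear combination, with bounded coefficients, of $O(L^2DN^{2J})$ products of $J$ \emph{blocks}
\[
\varphi(v)=\one_{d\mid v\mathbf l}\,\one_{\gcd(vW)=d}\,\Theta(k\overline{u_1}/u_2),\qquad vW=d(u_1,u_2),\qquad W=W^0\mat s00t.
\]
Here $(s,t)\in\mathcal P_u$ and $k=k(s,t)$. In part (a), $d=1$ and $W^0$ is the identity. In part (b),
\[
W^0=\mat{\ell_1}{fd}{-\ell_2}0\quad\text{or}\quad W^0=\mat{\ell_1}0{-\ell_2}{fd}.
\]
The vector $\mathbf l$ is the first column of $W^0$, and is primitive. We let the weight $w$ vary from block to block, which accounts for complex conjugates.

We have $\det W=bd$ with $b=st\ell f\asymp Bf$, where $\ell$ is $1$, $\ell_2$ or $\ell_1$ respectively. Put
\begin{equation}\label{eq:y}
y=\frac{Bf}{DHN},\qquad\text{so that}\qquad\frac{|k|dHy}b=x^{o(1)},\qquad yV^2=\frac L{fD}\cdot\frac{PN}H\,x^{1+o(1)}.
\end{equation}

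To each block attach the lattices $\Lambda=W\Z^2$ and $\Lambda'=\Z\mathbf l+d\Z^2$. If $g\in G$ has bottom row $v$, then $d\mid v\mathbf l$ exactly when $g\Lambda'=\Z\oplus d\Z$. For real $\sigma$, define
\[
\varphi(g,\sigma)=\begin{cases}\Theta(-kT_j^{-1}\sigma),&\text{if }g\Lambda'=\Z\oplus d\Z\text{ and }g\Lambda=T_j\Z^2\text{ for some }j,\\0,&\text{otherwise.}\end{cases}
\]
This is invariant under $(g,\sigma)\mapsto(\mat1101g,\sigma+1)$. Let $\Psi(g,\sigma)$ be the same combination of these lifted blocks. By \eqref{eq:y}, $y\,\partial_\sigma\varphi$ is $x^{o(1)}$ times a block with weight $tw(t)$.

Lemma \ref{lmm:Hermite} gives $\varphi(v)=\varphi(g,gW(0))$. Here $W(0)$ is $0$ or $\infty$, and both $g(0)$ and $g(\infty)$ are $\operatorname{Re}(gi)+O(V^{-2})$. Therefore
\[
\Psi(v)-\Psi(g,\operatorname{Re}(gi))\lessapprox\frac{L^2DN^{2J}H^J}{yV^2}\lessapprox x^{-1/4}.
\]
Sobolev's inequality now gives
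\[
|\Psi(v)|^2\ll1+\frac1y\int_{|\sigma-\operatorname{Re}(gi)|\le y}\bigl(|\Psi(g,\sigma)|^2+|y\,\partial_\sigma\Psi(g,\sigma)|^2\bigr)d\sigma.
\]
Since $\operatorname{Im}(gi)\asymp V^{-2}$, in this integral we have $e^{\varrho(\sigma+iy,gi)}\le X^2$ for some $X^2\asymp yV^2$. We insert the kernel $K$ of Lemma \ref{lmm:Kernel}, and use positivity to extend to all primitive $v$ and all real $\sigma$. Then we expand the squares. By the invariance noted above,
\begin{equation}\label{eq:Expand}
\sum_v|\Psi(v)|^2\lessapprox V^2+\frac1y\sum_F\Bigl|\sum_{g\in G}\int_0^1F(g,\sigma)K(\sigma+iy,gi)\,d\sigma\Bigr|.
\end{equation}
Here $F=\varphi_1\cdots\varphi_{2J}$ runs over the products of blocks which arise. We write $s_i,t_i,k_i,b_i,d_i,W_i^0$ for the data of $\varphi_i$.

Let $\Gamma\le G$ be the common stabilizer of the lattices attached to the blocks of $F$. It is a congruence subgroup containing $-1$, and $F$ depends on $g$ only through $g\Gamma$. So the inner sum in \eqref{eq:Expand} is the double integral of Lemma \ref{lmm:Kernel}, where $\mu_2$ is the unit mass at $i$ and
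\[
\int\psi\,d\mu_1=\sum_{g\in G/\Gamma}\int_0^1F(g,\sigma)\,\psi\bigl(g^{-1}(\sigma+iy)\bigr)\,d\sigma.
\]
We apply that lemma with $Y_1=N$ and $Y_2=N^{4J}$.

\subsection{The main terms}
These contribute $\ll V^2\sum_F|\mathbb E_{g\in G/\Gamma}\int_0^1F(g,\sigma)d\sigma|$ to \eqref{eq:Expand}, where $\mathbb E$ denotes an average. Expand each $\Theta$. A term with frequencies $h_i$ has the form $e(-\omega\sigma)F_0(g)$, where $\omega=\sum_ih_ik_id_i/b_i$ and $F_0(\mat1101g)=e(\omega)F_0(g)$. Its average over $g$ vanishes unless $\omega\in\Z$, and its integral then vanishes unless $\omega=0$.

The conditions $d_i\mid v\mathbf l_i$ hold for a proportion at most $1/[d_1,\dots,d_{2J}]$ of the cosets. The sum of this over the $d_i$ is $\lessapprox1$. So we fix the $d_i$ and count the solutions of $\omega=0$.

Put $m_i=b_i/f=s_it_i\ell_i'\asymp B$, where the $\ell_i'$ are the four primes in part (b) and equal $1$ in part (a). Put $C_i=m_{i+1}\cdots m_{2J}$ and $e_i=(m_i,k_id_iC_i)$. Given $h_1,\dots,h_{i-1}$, the equation $\sum h_ik_id_i/m_i=0$ determines $h_i$ modulo $m_i/e_i$. It also forces $h_1$ to be a non-zero multiple of $m_1/e_1$, and it determines $h_{2J}$. As $H\lessapprox B$ when $J=2$, the number of solutions is $\lessapprox(H/B)e_1\cdots e_{2J-1}$.

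Since $(k_i,s_it_i)=1$, we have
\[
e_i\le(\ell_i',k_id_iC_i)(s_i,d_iC_i)(t_i,d_iC_i).
\]
Summing this over $\ell_i'$ and then over $s_i,t_i$ gives $\lessapprox B$. We do so for $i=1,2,\dots$ in turn. The main terms therefore contribute
\begin{equation}\label{eq:MainTerm}
\lessapprox V^2B^{2J-1}H.
\end{equation}

\subsection{The sum $\mathcal K_2$}
Fix the $W_i^0$ and $d_i$, and let $\sum_{\mathbf s,\mathbf t}$ denote summation over the $2J$ pairs $(s_i,t_i)$. We claim that
\begin{equation}\label{eq:K2}
\sum_{\mathbf s,\mathbf t}\mathcal K_2\ll\sum_{\substack{\gamma\in G\\\|\gamma\|\ll Y_2}}\frac{\#\{\mathbf s,\mathbf t:\gamma\in\Gamma\}}{\|\gamma\|}\lessapprox N^{4J}.
\end{equation}
Suppose first that a column of some $W_i^0$ is an eigenvector of $\gamma$. Up to sign, such $\gamma$ lie in $O(1)$ cyclic unipotent groups. The sum of $\|\gamma\|^{-1}$ over them is $O(\LL)$, and there are $O(N^{4J})$ choices of $\mathbf s,\mathbf t$.

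Otherwise the off-diagonal entries of $\operatorname{adj}(W_i^0)\gamma W_i^0$ are non-zero integers, for every $i$. If $\gamma\in\Gamma$ then $W_i^{-1}\gamma W_i$ is integral. As $(s_i,t_i)=1$, it follows that $s_i$ divides one of these entries and $t_i$ divides the other. So there are $x^{o(1)}$ choices of $\mathbf s,\mathbf t$, while the sum of $\|\gamma\|^{-1}$ is $O(Y_2)$. This proves \eqref{eq:K2}.

\subsection{The sum $\mathcal K_1$}
Unfolding the definition gives
\[
\mathcal K_1=\sum_{\gamma\in G}\int_0^1\!\!\int_0^1\sum_{g\in G/\Gamma}|F(g,\sigma)F(\gamma g,\sigma')|\,\kappa_N\bigl(\gamma(\sigma+iy),\sigma'+iy\bigr)\,d\sigma\,d\sigma'.
\]
A coset $g\Gamma$ on which $F$ is non-zero is determined by the residues $j$ belonging to its $2J$ blocks. The sum over $g$ is therefore at most $\mathcal R_1\cdots\mathcal R_{2J}$, where for each block
\[
\mathcal R(\gamma,\sigma,\sigma')=\one_{\gamma\in\Gamma_0(d)}\sum_{\substack{j,j'\Mod b\\T_{j'}^{-1}\gamma T_j\in G}}\bigl|\Theta(-kT_j^{-1}\sigma)\,\Theta(-kT_{j'}^{-1}\sigma')\bigr|.
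\]
This step needs no coprimality between different blocks.

\begin{lmm}\label{lmm:Count}
Put $b^*=b+(H+N^2)(k,b)$. Then $\mathcal R\ll Hb^*$, and
\[
\mathcal I:=\sum_{\gamma\in G}\int_0^1\!\!\int_0^1\mathcal R(\gamma,\sigma,\sigma')\,\kappa_N\bigl(\gamma(\sigma+iy),\sigma'+iy\bigr)\,d\sigma\,d\sigma'\lessapprox y\Bigl(1+\frac NH\Bigr)Hb^*.
\]
\end{lmm}

\begin{proof}
Given $\gamma$, each of $j,j'$ determines the other. By Cauchy's inequality and orthogonality,
\[
\mathcal R\ll b\cdot\#\{|h|,|h'|\asymp H:\ b\mid k(h-h')\}\ll Hb^*.
\]

For the second bound, fix $\varepsilon>0$. By Poisson summation, up to a negligible error,
\[
\Theta(\omega)\ll H\sum_{m\in\Z}\one_{|\omega-m|\le x^\varepsilon/H}.
\]
This majorant is even, so we may assume $k>0$. Put $S_m=\mat1m0k$. The condition on $\sigma$ is that $(T_jS_m)^{-1}(\sigma+iy)$ has real part at most $x^\varepsilon/H$ in absolute value. By \eqref{eq:y}, it confines $\sigma$ to an interval of length $O(x^{2\varepsilon}y)$. It also puts this point within distance $O(\varepsilon\log x)$ of $i/H$.

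The summand is unchanged by $(j,m)\mapsto(j+b,m-k)$. It is also unchanged by $(\sigma,j)\mapsto(\sigma+1,j+d)$, if we replace $\gamma$ by $\gamma\mat1{-1}01$. Hence we may replace the range $\sigma\in[0,1)$, $0\le j<b$, $m\in\Z$ by the range $\sigma\in\mathbb R$, $0\le j<d$, $0\le m<k$. We do the same for $\sigma',j',m'$, and integrate. This gives
\[
\mathcal I\ll x^{O(\varepsilon)}H^2y^2\sum_{\substack{0\le j,j'<d\\0\le m,m'<k}}\sum_\gamma\kappa_{Nx^{O(\varepsilon)}}\bigl(\delta(i/H),i/H\bigr).
\]
Here $\gamma\in\Gamma_0(d)$ is such that $\gamma'=T_{j'}^{-1}\gamma T_j\in G$, and
\[
\delta=\mat{\delta_1}{\delta_2}{\delta_3}{\delta_4}=\mat k{-m'}01\gamma'\mat1m0k.
\]
The matrix $\delta$ is integral of determinant $k^2$. Its entry $\delta_3$ is $b/d$ times the lower left entry of $\gamma$, so $b\mid\delta_3$.

Each $\delta$ occurs at most $d\,(\delta_3,k)$ times. Indeed $\delta_3m\equiv\delta_4\Mod k$, which leaves at most $(\delta_3,k)$ values of $m$. The column lattice of $\delta S_m^{-1}$ then determines $m'$, and hence $\gamma'$. For each of the $d$ values of $j$, the row lattice of $T_j\gamma'^{-1}=\gamma^{-1}T_{j'}$ determines $j'$, and hence $\gamma$.

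The distance from $i/H$ to its image satisfies
\[
2k^2\cosh\varrho=\delta_1^2+H^2\delta_2^2+H^{-2}\delta_3^2+\delta_4^2.
\]
Consider the terms with $e^{\varrho/2}\asymp Z$, where $1\le Z\ll Nx^{O(\varepsilon)}$. They have $\delta_2\ll kZ/H$ and $\delta_3\ll HkZ$. Moreover $\delta_1\delta_4=k^2+\delta_2\delta_3$ is non-zero, because $s\mid\delta_3$, $s>1$ and $(s,k)=1$. So $\delta_2$ and $\delta_3$ determine $\delta$ up to $x^{o(1)}$ choices. Treating $\delta_3=0$ separately, we find that these terms contribute
\[
\lessapprox\frac dZ\Bigl(1+\frac{kZ}H\Bigr)\Bigl(k+\frac{HkZ(k,b)}b\Bigr)\le\frac{dk}b\Bigl(b\Bigl(1+\frac kH\Bigr)+(H+kZ)(k,b)\Bigr)
\]
to the sum. Finally $k\lessapprox N$ and $dkHy/b\lessapprox1$. Summing over dyadic $Z$ and letting $\varepsilon\to0$ proves the lemma.
\end{proof}

We use the second bound of the lemma for one block and the first bound for the others. Note that $(k,b)\le(a(t-s),\ell f)$ and $s\ne t$, so $\sum_{s,t}b^*\lessapprox N^2(Bf+H)$. Therefore
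\begin{equation}\label{eq:K1}
\sum_{\mathbf s,\mathbf t}\mathcal K_1\lessapprox y\Bigl(1+\frac NH\Bigr)\bigl(N^2H(Bf+H)\bigr)^{2J}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prp:Mean}]
Since $H\lessapprox PN$, the bound \eqref{eq:MainTerm} gives the first term in each part. There are $O(L^4D^2)$ choices of the $W_i^0$ and $d_i$. By \eqref{eq:K2}, \eqref{eq:K1} and Cauchy's inequality, the error terms from Lemma \ref{lmm:Kernel} contribute
\[
\lessapprox L^4D^2\,VN^{4J}\bigl(H(Bf+H)\bigr)^J\Bigl(1+\frac NH\Bigr)^{1/2}\Bigl(1+\frac{yV^2}{N^{4J+1}}\Bigr)^\vartheta
\]
to \eqref{eq:Expand}. We have $N^{4J+1}\le x$. By \eqref{eq:y}, the product of the last two factors is
\[
\lessapprox\Bigl(\frac{PN}H\Bigr)^{1/2+\vartheta}\Bigl(\frac L{fD}\Bigr)^\vartheta\Bigl(\frac x{N^{4J+1}}\Bigr)^\vartheta.
\]
The resulting bound increases with $H$ and with $D$. Replacing $H$ by $PN$ and $D$ by $L/f$ gives the second term in each part.
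\end{proof}

This completes the proofs of Proposition \ref{prp:Short} and Theorem \ref{thrm:Main}.

\section{Estimates near $x^{1/2}$}\label{sec:Half}

\begin{lmm}[Kloosterman fractions with three coefficients]\label{lmm:Three}
Let $x^{1/3}\le N\le x$ and $Z=N^{1/2500}$. Let $A,r_1,r_2$ be integers with $1\le|A|,r_1,r_2\le Z$. Then, for any $1$-bounded $f_1,f_2,f_3$,
\[
\mathscr U:=\sum_{\substack{s,t\sim N\\(sr_1,tr_2)=1}}f_1(s)f_2(t)f_3(s-t)\,e\Bigl(\frac{A\overline{sr_1}}{tr_2}\Bigr)\lessapprox\frac{N^2}{Z^2}.
\]
\end{lmm}

\begin{proof}
Let $\mathcal F(s,t)$ be the exponential, taken to be zero when the conditions of summation fail. Put $Y=Z^{64}$ and $L=\lfloor Z^{126}\rfloor$. For each integer $n\sim L$, a primitive vector lies in exactly one sublattice of $\Z^2$ of index $n$. For each such lattice choose a reduced basis, written as the rows of a matrix $W$ of determinant $n$.

If an entry of $W$ exceeds $Y$ in absolute value, the lattice has a non-zero vector of length $O(L/Y)$. A vector whose entries have greatest common divisor $m$ lies in at most $\sum_{d\mid m}d$ lattices of index $n$. So for each $n$ there are $\lessapprox(L/Y)^2\asymp L/Z^2$ such lattices. Each contains $O(N^2/L)$ of our vectors, and we discard them.

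Let $\mathcal W$ be the set of remaining matrices, and denote the columns of $W$ by $w_1,w_2$. Averaging over $n$ gives
\[
\mathscr U=\frac1L\sum_{|v|\le V}\sum_{W\in\mathcal W}f_1(vw_1)f_2(vw_2)f_3(v(w_1-w_2))\mathcal F(vW)+O\Bigl(\frac{x^{o(1)}N^2}{Z^2}\Bigr),
\]
where $v$ runs over integer row vectors and $V\asymp NY/L$.

Write $W=(\mathbf x-\mathbf z,\mathbf y-\mathbf z)$, and average over integer vectors $\mathbf z\in[-Y,Y]^2$. Then $\mathbf x,\mathbf y\in[-2Y,2Y]^2$. For fixed $v$, each $f_i$ is independent of one of $\mathbf x,\mathbf y,\mathbf z$. Three applications of Cauchy's inequality therefore remove all of them. With H\"older's inequality in $v$, this gives
\begin{equation}\label{eq:Box}
\mathscr U\lessapprox\frac{V^2Y^4}L\,\mathscr V^{1/8}+\frac{N^2}{Z^2},\qquad\frac{V^2Y^4}L\asymp N^2Z^6,
\end{equation}
where
\[
\mathscr V=\mathbb E\,\Bigl|\frac1{V^2}\sum_{|v|\le V}\prod_{i,j,k\in\{0,1\}}\one_{W_{ijk}\in\mathcal W}\ \mathcal C^{i+j+k}\mathcal F(vW_{ijk})\Bigr|.
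\]
Here $W_{ijk}=(\mathbf x_i-\mathbf z_k,\mathbf y_j-\mathbf z_k)$, the average is over the six vectors, and $\mathcal C$ is complex conjugation.

Put $n_{ijk}=\det W_{ijk}$, $\Pi=r_1r_2\prod n_{ijk}$ and
\[
m=-\frac{A\Pi}{r_1r_2}\sum_{i,j,k}\frac{(-1)^{i+j+k}}{n_{ijk}}.
\]
Then $m$ is an integer polynomial of bounded degree in the twelve coordinates. It is not identically zero: if $\mathbf x_0,\mathbf y_0,\mathbf z_0$ are collinear and the vectors are otherwise generic, then $n_{000}$ is the only determinant which vanishes. So the tuples with $m=0$ contribute $O(1/Y)$ to $\mathscr V$.

Now fix eight matrices in $\mathcal W$ with $m\ne0$. Only primitive $v$ contribute, and we may ignore the two with $v_1=0$. The size conditions confine $v$ to a convex set. Let $g=\mat{g_1}{g_2}{v_1}{v_2}\in G$. For each of the eight matrices $W$, apply Lemma \ref{lmm:Hermite} to $W\mat{r_1}00{r_2}$ with $d=1$. Since $|gW(0)-g_1/v_1|\le Y/N$, the product of the eight factors is
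\[
F_0(g)\,e\Bigl(\frac{mg_1}{\Pi v_1}\Bigr)+O\Bigl(\frac{ZY}N\Bigr),
\]
where $F_0$ is $1$-bounded and depends only on $g$ modulo $\Pi$.

Fix $v_1=\pm c_1c_2$, where $c_1\mid\Pi^\infty$ and $(c_2,\Pi)=1$. Fix also the class of $v_2$ modulo $c_1\Pi$. By the Chinese remainder theorem, we may choose $g_1\equiv\overline{v_2}\Mod{c_1c_2}$ in a fixed class modulo $c_1\Pi$. Then $g_2=(g_1v_2-1)/v_1$ is fixed modulo $\Pi$, so $F_0(g)$ is constant. The exponential is a constant times $e(\pm m\overline{c_1\Pi v_2}/c_2)$.

Completion and Weil's bound \cite[Corollary 11.12]{IK} show that the sum over $v_2$ in this class is $\lessapprox c_2^{1/2}+V|m|/(c_1c_2\Pi)$. There are $x^{o(1)}$ possible values of $c_1$. Summing over the classes and over $v_1$ therefore gives
\[
\lessapprox\Pi V^{3/2}+|m|V\ll Z\Pi V^{3/2}.
\]
Since $\Pi\ll Z^{1010}$ and $V\asymp Z^{2438}$, this is $O(V^2/Y)$. Hence $\mathscr V\lessapprox Z^{-64}$, and \eqref{eq:Box} proves the lemma.
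\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:Half}]
Choose one factorization $q=q_1q_2$ of each modulus. Let $r$ be the part of $q_1$ composed of primes at least $z_0$, and let $u=q/r$. After dyadic subdivision we have
\[
R\ll x^{2\delta_0},\qquad x^{1/2-3\delta_0}\le U\lessapprox x^{1/2-\eta},
\]
so Lemma \ref{lmm:Disp} applies.

For $\mathscr E_1$ we use \cite[Theorem 2]{DFI}, which states that for $A\ne0$
\[
\sum_{\substack{m\sim M',\,n\sim N'\\(m,n)=1}}\gamma_m\gamma'_n\,e\Bigl(\frac{A\overline m}n\Bigr)\ll_\varepsilon\|\gamma\|_2\|\gamma'\|_2(|A|+M'N')^{3/8}(M'+N')^{11/48+\varepsilon}.
\]
Fix $r_1,r_2,s,h$. The variables $t$ and $ur_1$ are $O(x^{1/2+4\delta_0})$, so the sum over $t$ and $u$ is $\lessapprox x^{0.99}(UR)^{-2}$. Since $H_1\lessapprox x^{6\delta_0}$, we obtain
\[
\mathscr E_1\lessapprox\frac{NH_1x^{0.99}}{U^2}\ll\frac{N^2}Ux^{-1/200}.
\]

In $\mathscr E_2$ we use \eqref{eq:Phase} and fix $r_1,r_2,h,k$. Then $u=a(t-s)/k$. Every remaining weight or condition involving $u$ is thus a function of $s-t$, and the sum over $s,t$ has the form in Lemma \ref{lmm:Three} with $A=hk$. Both $|hk|$ and the number of pairs $(h,k)$ are
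\[
\ll H_2N/U\lessapprox R^2N^2/x\ll x^{12\delta_0}.
\]
Since $Z\gg x^{20\delta_0}$, the lemma applies, and
\[
\mathscr E_2\lessapprox\frac{x^{12\delta_0}}U\cdot\frac{N^2}{Z^2}\ll\frac{N^2}Ux^{-\delta_0}.
\]
Both sums save a power of $x$, as required.
\end{proof}

Theorem \ref{thrm:Half} now follows.

\end{document}
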